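\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{coro}[defi]{Corollary}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bp}{\tilde{*}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Definite representatives for mapping classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the mapping class group of a surface with one boundary component, of any genus and with any number of punctures, has a left ordering whose positive cone is finitely generated. Thus there is a finite alphabet in which each nontrivial mapping class is represented by a positive word or by a negative word, but never by both. In particular these groups have isolated left orderings.
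\end{abstract}

\section*{Introduction}

Dehornoy's ordering of the braid group $B_n$ comes from a property of words: each nontrivial braid has a $\sigma$-definite representative, in which the generator of extreme index occurs with one sign only \cite{De94}. Such representatives can even be chosen of linear length \cite{Fr,FP}. Dubrovina and Dubrovin \cite{DD} gave the idea its strongest form. They found a finite set of braids such that each nontrivial braid is a product of elements of this set or a product of their inverses, but not both. In other words, $B_n$ has a left ordering whose positive cone is a finitely generated semigroup. Such an ordering is determined by finitely many inequalities, so it is an isolated point of the space of left orderings.

Few groups are known to have this property. Further examples, built mostly from central extensions and amalgamated products, are due to Navas \cite{Na}, Ito \cite{It}, Dehornoy \cite{De14} and Su \cite{Su}; see also \cite{MR,MMRT} for isolated orderings. Definite words have been sought in other Garside groups as well \cite{AP,FG}. The braid group is the mapping class group of a punctured disc, so one would like to know what happens for other surfaces with boundary. Their mapping class groups are left orderable \cite{RW,SW}, and strong rigidity theorems hold for their actions on the line and the circle \cite{MW,BCG}. As far as we know, however, no finitely generated positive cone, and no isolated ordering, had been found for a surface with one boundary component, except when the group is a braid group.

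Here we construct a finitely generated positive cone for \emph{every} compact orientable surface with one boundary component and finitely many punctures (Theorem~\ref{T:Main}). In genus zero we recover the ordering of Dubrovina and Dubrovin. In genus at least three the groups are perfect.

The proof is an induction with two kinds of steps. In the first we cut the surface along an arc, and we reverse the ordering given by the induction hypothesis, as in \cite{DD}. Cutting along a nonseparating arc creates a second boundary component, and then this step cannot be repeated. So in the second kind of step we cap the new boundary component with a disc. The kernel of capping is the product of $\ZZ$ with a free group of even rank, and it has a finitely generated positive cone. This cone can be combined with that of the quotient provided that it is far from being invariant under conjugation.

Section~\ref{S:Cones} fixes the vocabulary. In Section~\ref{S:Paths} we give a criterion for a cone coming from an action to be finitely generated. We use it in Section~\ref{S:Ext} to treat extensions with kernel $F_{2h}\times\ZZ$, and in Section~\ref{S:Arcs} to treat the action of a mapping class group on arcs. Section~\ref{S:Main} contains the main theorem. The last section deals with two boundary components and says what remains open.

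\section{Positive cones}\label{S:Cones}

In this section we recall how left orderings are obtained from actions.

\begin{defi}
Let $G$ be a group.

$(i)$ A \emph{positive cone} of $G$ is a subsemigroup $P$ such that $G$ is the disjoint union of $P$, $\{1\}$ and $P^{-1}$. The associated left ordering is given by $g<h$ if $g^{-1}h\in P$.

$(ii)$ The cone $P$ is \emph{finitely generated} if it is finitely generated as a semigroup.

$(iii)$ A central element $z$ of $G$ is \emph{cofinal} for $P$ if, for each $g$ in $G$, we have $gz^N\in P$ for all large $N$.
\end{defi}

A product of positive elements is at least as large as its first factor. Hence a nonempty finitely generated cone has a \emph{least element}, namely its least generator. If $P$ is a finitely generated cone with least element $a$ and cofinal element $z$, then $P^{-1}$ is a finitely generated cone with least element $a^{-1}$ and cofinal element $z^{-1}$.

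All actions on totally ordered sets will preserve the order. Assume that $G$ acts on such a set, let $x$ be a point, and let $Q$ be a positive cone of the stabilizer $H$ of $x$. Then
\[
P=Q\cup\{g\in G\mid gx>x\}
\]
is a positive cone of $G$, which we call the cone \emph{induced} by $x$ and $Q$. The subgroup $H$ is convex for the associated ordering. So the least element of $Q$, if there is one, is also the least element of $P$.

The same remarks apply to an extension $1\to K\to G\to\overline G\to1$. Given cones $Q$ of $K$ and $\overline P$ of $\overline G$, the union of $Q$ and the preimage of $\overline P$ is a cone of $G$, called \emph{lexicographic}.

\section{Increasing paths}\label{S:Paths}

We now give conditions under which an induced cone is finitely generated. Throughout this section $G$ acts on a totally ordered set $Y$, we fix a point $x$ of $Y$, and we write $X$ for its orbit and $H$ for its stabilizer. A sequence $(y_N)$ \emph{converges} to $b$ if, whenever $a<b<c$, we have $a<y_N<c$ for all large $N$.

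\begin{defi}
Let $Z$ be a $G$-invariant subset of $Y$. A \emph{system of steps} for $Z$ is a set of pairs $(a,b)$ of points of $Z$ with $a<b$, called \emph{steps}, such that

$(i)$ the set of steps is a union of finitely many $G$-orbits;

$(ii)$ any two points $a<b$ of $Z$ are joined by a sequence $a=a_0<\dots<a_r=b$ in which each $(a_{i-1},a_i)$ is a step.
\end{defi}

This is the analogue of the existence of $\sigma$-definite representatives. In practice one first finds steps for a set made of several orbits. The next lemma removes the unwanted ones.

\begin{lemm}\label{L:Bypass}
Assume that $Y$ has a system of steps. Assume also that, for each $b$ in $Y\setminus X$, the group $\Stab(b)$ is finitely generated, and that there are a central element $v$ of $\Stab(b)$ and points $y^-<b<y^+$ of $X$ such that $(v^Ny^-)$ and $(v^Ny^+)$ converge to $b$. Then $X$ has a system of steps.
\end{lemm}

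\begin{proof}
There are finitely many orbits in $Y$, as there are finitely many orbits of steps. Choose a point $b$ in each orbit other than $X$, together with $v$, $y^-$ and $y^+$. The convergence implies $vy^->y^-$ and $vy^+<y^+$. Let $T$ be a finite symmetric generating set of $\Stab(b)$. For $t$ in $T$ we have $t^{-1}y^-<b$, so there is $k\ge1$ such that $tv^ky^->y^-$ for all $t$ in $T$. We declare that all $G$-translates of the following pairs are \emph{short}:
\[
(y^-,\,tv^ky^-)\ \text{ for } t\in T,\qquad (y^-,\,y^+),\qquad (vy^+,\,y^+).
\]

For $g$ in $G$, call $gy^-$ a \emph{lower gate} and $gy^+$ an \emph{upper gate} of the point $gb$. A point of $X$ is its own unique lower and upper gate. We claim that each lower gate of a point is joined to each of its upper gates by a (possibly empty) sequence of short pairs. It is enough to join $y^-$ to $hy^+$ for $h$ in $\Stab(b)$. Write $h=t_1\cdots t_r$ with $t_i\in T$. As $v$ is central in $\Stab(b)$, consecutive points in
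\[
y^-<t_1v^ky^-<t_1t_2v^{2k}y^-<\dots<hv^{rk}y^-<hv^{rk}y^+<hv^{rk-1}y^+<\dots<hy^+
\]
form short pairs. This proves the claim.

Now choose one step $(a,a')$ in each orbit of steps of $Y$. By the convergence assumption, $a'$ has a lower gate $q>a$, and then $a$ has an upper gate $p<q$. We declare that the translates of $(p,q)$ are short too. Altogether there are finitely many orbits of short pairs, and each consists of increasing pairs of points of $X$.

Finally take two points of $X$ and a sequence of steps $a_0<\dots<a_r$ of $Y$ joining them. For each $i$, a short pair leads from an upper gate of $a_{i-1}$ to a lower gate of $a_i$. By the claim, these pairs can be linked together by short pairs.
\end{proof}

Let $Q$ be a cone of $H$. In a product of positive elements one can only move upwards inside each coset of $H$. The following proposition uses a central element of $H$ to make up for this. The element is negative for $Q$, although it moves the points of $X$ upwards.

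\begin{prop}\label{P:Criterion}
Assume that $X$ has a system of steps, and that infinitely many points of $X$ lie between any two distinct points of $X$. Let $u$ be a central element of $H$ such that $uy\ge y$ for all $y$ in $X$, with equality for only finitely many $y$ in each bounded interval. Let $Q$ be a finitely generated cone of $H$ for which $u^{-1}$ is cofinal. Then the cone $P$ induced by $x$ and $Q$ is finitely generated.
\end{prop}

\begin{proof}
Choose a finite subset $\Sigma$ of $G$ such that the pairs $(x,sx)$, for $s\in\Sigma$, represent the orbits of steps. Let $g$ satisfy $gx>x$, and let $x=g_0x<\dots<g_rx=gx$ be a sequence of steps, with $g_0=1$ and $g_r=g$. Each $g_{i-1}^{-1}g_i$ lies in $HsH$ for some $s$ in $\Sigma$. So it is enough to show that each $HsH$ is contained in the semigroup generated by $Q$ and finitely many elements of $P$.

Fix $s$ in $\Sigma$. There is a point $y$ of $X$ with $x<y<sx$ which is fixed neither by $u$ nor by $sus^{-1}$. Write $y=s_1x$ and put
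\[
s_2=s_1^{-1}s,\qquad w_1=s_1^{-1}us_1,\qquad w_2=s_2us_2^{-1}.
\]
The inequalities $x<y<sx$ show that $s_1$ and $s_2$ lie in $P$. From $uy>y$ we get $w_1\in P$. As $s_2^{-1}x=s^{-1}y$ and $us^{-1}y>s^{-1}y$, we get $w_2\in P$. For $h,h'$ in $H$ and $N\ge1$ we have
\[
hsh'=(hu^{-N})\cdot s_1\,w_1^N\,w_2^N\,s_2\cdot(u^{-N}h'),
\]
and the two outer factors lie in $Q$ when $N$ is large.
\end{proof}

\section{Extensions by $F_{2h}\times\ZZ$}\label{S:Ext}

Fix $h\ge1$, and let $F_{2h}$ be the free group of rank $2h$. Mann and Rivas \cite{MR} showed that $F_{2h}\times\ZZ$ has isolated orderings, and Su \cite{Su} found a finitely generated cone in $F_2\times\ZZ$. We do not claim the finite generation in the next proposition as new. We prove it because we need some extra information on the cone.

Let $\Gamma\subset\mathrm{PSL}_2(\RR)$ be the fundamental group of a complete hyperbolic surface of genus $h$ and finite area, with one cusp. It acts on the circle at infinity, which we identify with $\RR/\ZZ$. Let $\widetilde\Gamma$ be the group of all lifts to $\RR$ of elements of $\Gamma$, and let $z$ be the translation by $1$. As $\Gamma$ is free, $\widetilde\Gamma$ is isomorphic to $F_{2h}\times\langle z\rangle$. The \emph{translation number} $\tau(f)=\lim f^N(0)/N$ satisfies $\tau(f^mz^j)=m\tau(f)+j$. If $\tau(f)>0$, then $f$ moves every point upwards.

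\begin{prop}\label{P:Free}
The group $\widetilde\Gamma$ has a finitely generated cone $Q$ which contains every $f$ with $\tau(f)>0$, and whose least element lies in $z^k[\widetilde\Gamma,\widetilde\Gamma]$ for some odd integer $k$.
\end{prop}

\begin{proof}
Let $X\subset\RR$ be the preimage of the set of parabolic fixed points. It is a single dense orbit. The stabilizer of a point $x$ of $X$ is generated by a lift $u$ of a parabolic element. The fixed points of $u$ are the points of $x+\ZZ$, and we choose $u$ so that it moves all other points upwards.

Lift an ideal triangulation of the surface to the hyperbolic plane. Call $(a,b)$ a step if $a<b<a+1$ and the images of $a$ and $b$ in the circle are the ends of an edge. There are finitely many orbits of steps. Let $a<b<a+1$ be points of $X$ which do not form a step. The geodesic between their images crosses finitely many triangles, and these form an ideal polygon. One of the two halves of its boundary gives a sequence of steps from $a$ to $b$. If $b\ge a+1$, we first insert intermediate points of $X$. So we have a system of steps.

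By Proposition~\ref{P:Criterion}, the cone $Q$ induced by $x$ and $\{u^{-N}\mid N\ge1\}$ is finitely generated. It contains each $f$ with $\tau(f)>0$, and its least element is $u^{-1}$.

The group $\widetilde\Gamma$ is the fundamental group of the unit tangent bundle of the surface. There $z$ is represented by a fibre and $u^{\pm1}$ by the tangent lift of a horocycle around the cusp. By the Poincar\'e--Hopf formula, this lift is homologous to $\pm(2h-1)$ times the fibre.
\end{proof}

A lexicographic cone built from two finitely generated cones need not be finitely generated, as $\ZZ^2$ shows. It is finitely generated in the following situation.

\begin{prop}\label{P:Ext}
Let $1\to K\to G\to\overline G\to1$ be an exact sequence with $K\cong F_{2h}\times\langle z\rangle$, where $z$ has infinite order and is central in $G$. Let $\overline P$ be a finitely generated cone of $\overline G$ whose least element $\bar a$ acts nontrivially on $H_1(K/\langle z\rangle;\ZZ)$. Then $G$ has a finitely generated cone which contains the preimage of $\overline P$, and whose least element lies in $z^k[K,K]$ for some odd integer $k$.
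\end{prop}

\begin{proof}
Let $a$ be a lift of $\bar a$, and let $\alpha$ be the automorphism $f\mapsto a^{-1}fa$ of $K$. Identify $K$ with $\widetilde\Gamma$ so that the two meanings of $z$ agree.

We may assume $\tau\circ\alpha\ne\tau$. Indeed, there is a homomorphism $\chi\colon K\to\ZZ$ with $\chi(z)=0$ and $\chi\circ\alpha\ne\chi$. Composing the identification with the automorphism $f\mapsto fz^{\chi(f)}$ replaces $\tau$ by $\tau+\chi$, and these two functions cannot both be invariant under $\alpha$.

Let $Q$ be the cone of Proposition~\ref{P:Free}. Choose $f_0$ with $\tau(f_0)>\tau(\alpha(f_0))$. For large $m$ there is an integer $j$ with
\[
m\,\tau(\alpha(f_0))<j<m\,\tau(f_0)-1.
\]
Then $f=f_0^mz^{-j}$ satisfies $\tau(f)>1$ and $\tau(\alpha(f))<0$. So the elements $q=fz^{-1}$ and $q'=\alpha(f)^{-1}$ lie in $Q$. We have $qaq'=z^{-1}a$. As $z$ is central, induction gives $q^Naq'^N=z^{-N}a$ for all $N\ge1$. Hence, for every $f'$ in $K$ and $N$ large,
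\begin{equation}\label{E:Coset}
f'a=(f'z^N)\,q^N\,a\,q'^N\in QaQ.
\end{equation}

Let $P$ be the lexicographic cone. For each generator $\bar b\ne\bar a$ of $\overline P$, the element $\bar a^{-1}\bar b$ is positive; choose a lift of it. Let $M\subset P$ be the semigroup generated by $Q$, $a$ and these finitely many lifts. Each element of $\overline P$ is the image of a word in $a$ and the chosen lifts which begins with $a$. So each element of $P\setminus Q$ is such a word multiplied on the left by an element of $K$, and it lies in $M$ by \eqref{E:Coset}. Thus $P=M$ is finitely generated. Its least element is that of $Q$.
\end{proof}

\section{Arcs}\label{S:Arcs}

Let $S_{g,p}$ be the compact orientable surface of genus $g$ with one boundary component, from which $p$ interior points have been removed. The mapping class group $\Mod(S)$ of a surface $S$ consists of the isotopy classes of orientation-preserving homeomorphisms which fix the boundary pointwise. The punctures may be permuted, so $\Mod(S_{0,n})=B_n$. We write $T_c$ for the Dehn twist about a curve $c$, and $T_\partial$ for the twist about the boundary. We refer to \cite{FM} for the standard facts on these groups, in particular for the change of coordinates principle.

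In this section $S=S_{g,p}$, with $g\ge1$ or $p\ge3$. We check that the action of $\Mod(S)$ on arcs satisfies the assumptions of Section~\ref{S:Paths}.

\subsection*{The ordering of arcs}
We first recall the Nielsen--Thurston construction; see \cite{SW}. Give $S$ a hyperbolic metric with geodesic boundary and with cusps at the punctures. Fix a point $*$ of $\partial S$ and a lift $\bp$ in the universal cover. Adding the points at infinity turns the universal cover into a closed disc. The boundary of this disc, with $\bp$ removed, is a line $L$. We order it from left to right, as seen from $\bp$. By taking the lifts which fix $\bp$, we get an action of $\Mod(S)$ on $L$ by increasing homeomorphisms.

We choose the direction of Dehn twists so that they move points to the right. Their action is as follows. Let $c_1,\dots,c_r$ be disjoint simple closed geodesics in the interior of $S$, and let $R$ be the component containing $\bp$ of the complement of their lifts. Each lift which borders $R$ cuts off an open interval of $L$. A product $\prod T_{c_i}^{n_i}$ with all $n_i\ne0$ preserves each of these intervals and fixes all other points of $L$. In an interval cut off by a lift of $c_i$, it moves every point to the right if $n_i>0$, and to the left if $n_i<0$. Away from the boundary line through $\bp$, the twist $T_\partial$ acts as a deck transformation preserving that line.

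An \emph{arc} is the homotopy class of an oriented simple path which starts at $*$, ends at a puncture or at $*$, and is not homotopic into $\partial S$. We call it a \emph{ray} in the first case and a \emph{loop} in the second. Arcs are represented by geodesics, and these are in minimal position. An arc is determined by the \emph{end} of its lift starting at $\bp$, which is a point of $L$. So the set of arcs is totally ordered. The positive powers of $T_\partial$ carry any arc beyond any other. Two arcs are \emph{disjoint} if their interiors are.

The next lemma is essentially \cite[Lemma~5.2]{HKM}.

\begin{lemm}\label{L:Surgery}
Any two arcs $a<b$ are joined by an increasing sequence of arcs in which consecutive terms are disjoint.
\end{lemm}

\begin{proof}
We use induction on the number $i(a,b)$ of interior intersection points. Assume that it is positive, and let $q$ be the first such point along $b$. Follow $b$ up to $q$, turn left, and follow $a$ to one of its endpoints. This gives a simple path $a'$. After a small isotopy it is disjoint from $a$, and it meets $b$ fewer than $i(a,b)$ times.

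Let $\tilde a$ and $\tilde b$ be the lifts starting at $\bp$. The end of $a'$ is the endpoint, on the left of $\tilde b$, of a lift of $a$ which crosses $\tilde b$. This lift does not cross $\tilde a$, and it does not end at $\bp$. So the end of $a'$ is smaller than that of $b$, and not smaller than that of $a$. In particular $a'$ is an arc. It is different from $a$ because $i(a',b)<i(a,b)$. Hence $a<a'<b$, and we apply the induction hypothesis to $a'$ and $b$.
\end{proof}

A loop \emph{returns on the left} or \emph{on the right} according to the position at $*$ of its final segment relative to its initial segment. We also regard a loop $\gamma$ as a deck transformation, so that its end is $\gamma\bp$. We write $\gamma^\infty$ for the limit of $\gamma^N\bp$. The following lemma describes the gaps which appear in McShane's identity \cite{Mc}.

\begin{lemm}\label{L:Gap}
Let $\gamma$ be a loop. Then $\gamma^\infty<\gamma\bp$ if $\gamma$ returns on the left, and $\gamma^\infty>\gamma\bp$ if it returns on the right. In both cases no arc ends strictly between these two points.
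\end{lemm}

\begin{proof}
By symmetry we may assume that $\gamma$ returns on the left. Let $\tilde\gamma$ be its lift starting at $\bp$. The next lift $\gamma\tilde\gamma$ leaves $\gamma\bp$ on the left of $\tilde\gamma$ and does not cross it, so $\gamma^2\bp<\gamma\bp$. It follows that $\gamma^\infty<\gamma\bp$, and that the deck transformation $\gamma$ moves each point of the interval $(\gamma^\infty,\gamma\bp)$ to the left. If $\xi$ lies in this interval, then $\gamma\xi<\xi<\gamma\bp$. So the geodesic from $\bp$ to $\xi$ crosses its image under $\gamma$, and its projection is not simple.
\end{proof}

\subsection*{Blocks}
Some arcs are consecutive in the ordering, and we group them together. If a loop $\gamma$ returns on the left, then sliding its endpoint once around $\partial S$ gives a loop $\gamma'$ which returns on the right. We call $\gamma$ and $\gamma'$ \emph{twins}. Their ends are consecutive lifts of $*$ on one boundary line, with $\gamma<\gamma'$, so no arc lies between them.

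Each ray $b$ lies in a once-punctured disc bounded by a loop $\lambda$, which we orient so that $\lambda<b<\lambda^{-1}$. The end of $b$ is $\lambda^\infty=(\lambda^{-1})^\infty$. By Lemma~\ref{L:Gap}, no other arc lies between $\lambda$ and $\lambda^{-1}$. As $S$ is not the twice-punctured disc, the twins of $\lambda$ and $\lambda^{-1}$ do not bound once-punctured discs.

\begin{defi}
A \emph{ray block} consists of a ray $b$, the two loops $\lambda^{\pm1}$ and their twins. A \emph{loop block} is a pair of twins which is not contained in a ray block. We denote by $Y$ the set of all blocks. We denote by $X$ the set of ray blocks if $p\ge1$, and the set of nonseparating loop blocks if $p=0$.
\end{defi}

The blocks partition the set of arcs into finite intervals. So $Y$ is a totally ordered set on which $\Mod(S)$ acts. By change of coordinates, $X$ is a single orbit.

The least arc $\gamma^-$ of a block $b$ is a loop returning on the left, and its greatest arc $\gamma^+$ is a loop returning on the right. Pushing $\gamma^-$ to the left and $\gamma^+$ to the right gives two disjoint curves, which are isotopic to closed geodesics $c^-$ and $c^+$ in the interior of $S$. Let $R_b$ be the component of $S\setminus(c^-\cup c^+)$ which contains $*$. For a ray block, $c^-=c^+$ and $R_b$ is a once-punctured annulus. For a loop block, $R_b$ is a pair of pants, and $c^-\ne c^+$ unless $S=S_{1,0}$.

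The axes of $\gamma^-$ and $\gamma^+$ border the lift of $R_b$ which contains $\bp$. They cut off intervals $I^-$ and $I^+$ of $L$. The right endpoint of $I^-$ is $(\gamma^-)^\infty$, and the left endpoint of $I^+$ is $(\gamma^+)^\infty$.

\begin{lemm}\label{L:Converge}
For each block $b$, there are blocks $y^-<b<y^+$ in $X$ such that $(T_{c^-}^Ny^-)$ and $(T_{c^+}^{-N}y^+)$ converge to $b$. If $c^-\ne c^+$ and $v=T_{c^-}T_{c^+}^{-1}$, then $(v^Ny^-)$ and $(v^Ny^+)$ converge to $b$ as well.
\end{lemm}

\begin{proof}
Some arc in a block of $X$ crosses $c^-$ essentially. Consider its initial segment, up to the first crossing. By change of coordinates, a mapping class preserving $c^-$ takes this segment to the one that leads from $\bp$ to the axis of $\gamma^-$. So there is an arc which ends in $I^-$ and whose block $y^-$ lies in $X$.

Both $T_{c^-}$ and $v$ move every point of $I^-$ to the right. So the ends of the iterates of this arc increase to $(\gamma^-)^\infty$. This point is not the end of an arc, and by Lemma~\ref{L:Gap} no arc ends between it and $\gamma^-\bp$. Hence the iterates eventually exceed every block smaller than $b$. The argument for $y^+$ is symmetric.
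\end{proof}

Now fix $x$ in $X$, with stabilizer $H$, and consider the geodesics $c^\pm$ attached to $x$. Put $u=T_{c^-}$ if $c^-=c^+$, and $u=T_{c^-}T_{c^+}$ otherwise. The group $H$ is the mapping class group of the surface obtained by cutting $S$ along an arc of $x$ (along the ray, if there is one). There are three cases.

$(a)$ If $p\ge1$, then $H=\Mod(S_{g,p-1})$ and $u$ is the boundary twist.

$(b)$ If $S=S_{1,0}$, then $H=\langle u\rangle$ and $u$ is a twist about a nonseparating curve.

$(c)$ If $p=0$ and $g\ge2$, then $H=\Mod(S')$, where $S'$ has genus $g-1$ and two boundary components, and $u$ is the product of the two boundary twists.

\begin{prop}\label{P:Cut}
Assume that $H$ has a finitely generated cone $Q$ for which $u$ is cofinal. Then the cone of $\Mod(S)$ induced by $x$ and $Q^{-1}$ is finitely generated, and $T_\partial$ is cofinal for it.
\end{prop}

\begin{proof}
Call a pair of blocks $a<b$ a step if some arc of $a$ is disjoint from some arc of $b$. By change of coordinates there are finitely many orbits of steps. By Lemma~\ref{L:Surgery} they form a system of steps for $Y$.

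Let $b$ be a block in $Y\setminus X$. It is a loop block and $S\ne S_{1,0}$, so its two geodesics are distinct. Its stabilizer is the mapping class group of the surface cut along a loop of $b$. This group is finitely generated, and it contains the element $v$ of Lemma~\ref{L:Converge} in its centre. So $X$ has a system of steps, by Lemmas~\ref{L:Converge} and~\ref{L:Bypass}. Lemma~\ref{L:Converge} also shows that infinitely many points of $X$ lie between any two blocks.

The element $u$ is central in $H$ and moves no block to the left. The blocks that it fixes consist of arcs contained in $R_x$. This surface is a pair of pants or a once-punctured annulus, so up to powers of $T_\partial$ it contains only finitely many arcs. Hence $u$ fixes finitely many blocks in each bounded interval.

As $u^{-1}$ is cofinal for $Q^{-1}$, Proposition~\ref{P:Criterion} shows that the induced cone is finitely generated. Finally, for each mapping class $f$ we have $fT_\partial^Nx=T_\partial^Nfx>x$ when $N$ is large.
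\end{proof}

\section{The main theorem}\label{S:Main}

It remains to produce the cone of $H$ in case $(c)$. For this we carry some information on the least element through the induction.

\begin{defi}
A cone of $\Mod(S_{g,p})$ is \emph{good} if it is finitely generated, $T_\partial$ is cofinal for it, and its least element acts nontrivially on $H_1(S_{g,p};\ZZ)$.
\end{defi}

Assume that $2g+p$ is even and positive. Let $S'$ be obtained from $S=S_{g,p}$ by removing an open disc, and let $\partial'$ be the new boundary component. Capping $\partial'$ gives the Birman exact sequence \cite[Section~4.2.5]{FM}
\begin{equation}\label{E:Birman}
1\longrightarrow K\longrightarrow\Mod(S')\longrightarrow\Mod(S)\longrightarrow1,
\end{equation}
where $K$ is the fundamental group of the unit tangent bundle of $S$. This bundle is trivial, and its fibre corresponds to the central element $T_{\partial'}$. So $K\cong F_{2g+p}\times\langle T_{\partial'}\rangle$. The action of $\Mod(S)$ on $H_1(K/\langle T_{\partial'}\rangle;\ZZ)=H_1(S;\ZZ)$ is the natural one.

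\begin{lemm}\label{L:Cap}
If $\Mod(S)$ has a good cone, then $\Mod(S')$ has a finitely generated cone for which $T_\partial T_{\partial'}$ is cofinal, and whose least element lies in $T_{\partial'}^k[K,K]$ for some odd integer $k$.
\end{lemm}

\begin{proof}
Apply Proposition~\ref{P:Ext} to \eqref{E:Birman}. The element $T_\partial T_{\partial'}$ is central, and it is cofinal because its image in $\Mod(S)$ is.
\end{proof}

The parity of $k$ is what allows the induction to go on.

\begin{lemm}\label{L:Homology}
Assume $g\ge2$. Let $S'\subset S_{g,0}$ be the surface of case $(c)$, let $\partial'$ be one of its boundary components, and let $K$ be the kernel of capping $\partial'$. If $k$ is odd, then every element of $T_{\partial'}^k[K,K]$ acts nontrivially on $H_1(S_{g,0};\ZZ)$.
\end{lemm}

\begin{proof}
Let $\langle\cdot,\cdot\rangle$ be the intersection form, and let $e$ be the class of the nonseparating curve $\partial'$. Choose $e'$ with $\langle e',e\rangle=1$, and let $V$ be the orthogonal complement of $e$ and $e'$. The image of $H_1(S';\ZZ)$ is $e^\perp$, and $e^\perp/\ZZ e$ is the homology of the capped surface. So each element of $K$ fixes $e$ and acts trivially on $e^\perp/\ZZ e$. A symplectic automorphism with these two properties has the form
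\[
e\mapsto e,\qquad e'\mapsto e'+\xi+je,\qquad y\mapsto y-\langle\xi,y\rangle e\quad(y\in V),
\]
for a unique pair $(\xi,j)$ in $V\times\ZZ$. These pairs multiply by the rule
\[
(\xi,j)(\xi',j')=(\xi+\xi',\,j+j'-\langle\xi,\xi'\rangle).
\]
So every commutator, and hence every element of $[K,K]$, acts as $(0,j)$ with $j$ even. The twist $T_{\partial'}$ acts as $(0,\pm1)$. Therefore an element of $T_{\partial'}^k[K,K]$ acts as $(0,j)$ with $j$ odd.
\end{proof}

\begin{theo}\label{T:Main}
For all $g,p\ge0$, the group $\Mod(S_{g,p})$ has a finitely generated positive cone. If $g\ge1$ or $p\ge2$, that is, if the group is nontrivial, then it has a good cone.
\end{theo}

\begin{proof}
We prove the second statement by induction on $g$ and, for fixed $g$, on $p$. The group $\Mod(S_{0,2})$ is generated by a half twist. This element exchanges the punctures and its square is $T_\partial$, so its positive powers form a good cone.

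In all other cases we have $g\ge1$ or $p\ge3$, and we use the notation of Section~\ref{S:Arcs}. It is enough to find a finitely generated cone $Q$ of $H$ for which $u$ is cofinal, and whose least element $q$ acts nontrivially on $H_1(S_{g,p};\ZZ)$. Indeed, the cone of Proposition~\ref{P:Cut} then has least element $q^{-1}$, so it is good.

In case $(a)$, we take for $Q$ a good cone of $\Mod(S_{g,p-1})$. Its least element acts nontrivially on $H_1(S_{g,p-1};\ZZ)$, and this group embeds equivariantly in $H_1(S_{g,p};\ZZ)$.

In case $(b)$, we take $Q=\{u^N\mid N\ge1\}$. A twist about a nonseparating curve acts nontrivially on homology.

In case $(c)$, capping one boundary component of $S'$ gives $S_{g-1,0}$. Its mapping class group has a good cone by the induction hypothesis. Lemma~\ref{L:Cap} provides a finitely generated cone $Q$ of $H=\Mod(S')$ for which $u$ is cofinal. Its least element acts nontrivially on $H_1(S_{g,0};\ZZ)$ by Lemma~\ref{L:Homology}.
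\end{proof}

For $g=0$ only case $(a)$ occurs. The construction then reverses the sign at each level of the chain $B_2\subset B_3\subset\dots\subset B_p$, and it gives the ordering of \cite{DD}. In general we obtain the promised definite representatives.

\begin{coro}\label{C:Words}
For all $g,p\ge0$, there is a finite subset $A$ of $\Mod(S_{g,p})$ with the following properties.

$(i)$ No nonempty word in $A$ represents the identity.

$(ii)$ Each nontrivial mapping class is represented by a word in $A$ or by a word in $A^{-1}$, and not by both.

$(iii)$ There is exactly one left ordering in which all elements of $A$ are positive. In particular, this ordering is an isolated point of the space of left orderings of $\Mod(S_{g,p})$.
\end{coro}

\begin{proof}
Let $A$ generate the cone $P$ of Theorem~\ref{T:Main}. Points $(i)$ and $(ii)$ say that $P$ is a positive cone. A positive cone containing $A$ contains $P$, so it is equal to $P$.
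\end{proof}

\section{Two boundary components}

The capping step gives some further surfaces.

\begin{prop}
Let $S'$ be a compact orientable surface with two boundary components, from which an even number of points has been removed. Then $\Mod(S')$ has a finitely generated positive cone.
\end{prop}

\begin{proof}
If $S'$ is an annulus, then the group is $\ZZ$. Otherwise, combine Theorem~\ref{T:Main} and Lemma~\ref{L:Cap}.
\end{proof}

Our method does not settle the case of two boundary components and an odd number of punctures, nor that of more boundary components. There the kernel of capping can be $F_r\times\ZZ$ with $r$ odd, and this group has no isolated left ordering \cite{MMRT}. Some restriction is necessary, since the mapping class group of a pair of pants is $\ZZ^3$.

Finally, unlike the $\sigma$-definite words of \cite{Fr,FP}, the words of Corollary~\ref{C:Words} are not short when $g\ge2$. The kernel $K$ is then a convex subgroup, so a word in $A$ which represents an element of $K$ only uses letters that lie in $K$. On the other hand $K$ is exponentially distorted, as one sees by conjugating with the powers of a pseudo-Anosov class of the capped surface. We do not know whether these groups have other finitely generated cones in which every positive element is represented by a word of linear length.

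\begin{thebibliography}{99}

\bibitem{AP} D. Arcis and L. Paris, \emph{Ordering Garside groups}, arXiv:1706.00655.

\bibitem{BCG} I. Ba, A. Clay and T. Ghaswala, \emph{Rigidity of braid group actions on $\RR$ and of low-genus mapping class group actions on $S^1$}, Ann. Inst. Fourier, to appear; arXiv:2312.10727.

\bibitem{De94} P. Dehornoy, \emph{Braid groups and left distributive operations}, Trans. Amer. Math. Soc. \textbf{345} (1994), 115--150.

\bibitem{De14} P. Dehornoy, \emph{Monoids of $O$-type, subword reversing, and ordered groups}, J. Group Theory \textbf{17} (2014).

\bibitem{DD} T. V. Dubrovina and N. I. Dubrovin, \emph{On braid groups}, Sb. Math. \textbf{192} (2001), 693--703.

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{Fr} J. Fromentin, \emph{Every braid admits a short sigma-definite expression}, J. Eur. Math. Soc. \textbf{13} (2011).

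\bibitem{FG} J. Fromentin and E. Godelle, \emph{Alternating decomposition of a product in a spherical type Artin--Tits monoid}, arXiv:2609.04757.

\bibitem{FP} J. Fromentin and L. Paris, \emph{A simple algorithm for finding short sigma-definite representatives}, arXiv:1101.1400.

\bibitem{HKM} K. Honda, W. Kazez and G. Mati\'c, \emph{Right-veering diffeomorphisms of compact surfaces with boundary}, Invent. Math. \textbf{169} (2007).

\bibitem{It} T. Ito, \emph{Dehornoy-like left orderings and isolated left orderings}, J. Algebra \textbf{374} (2013); arXiv:1102.4669.

\bibitem{MMRT} D. Malicet, K. Mann, C. Rivas and M. Triestino, \emph{Ping-pong configurations and circular orders on free groups}, Groups Geom. Dyn. \textbf{13} (2019).

\bibitem{MR} K. Mann and C. Rivas, \emph{Group orderings, dynamics, and rigidity}, Ann. Inst. Fourier \textbf{68} (2018).

\bibitem{MW} K. Mann and M. Wolff, \emph{Rigidity of mapping class group actions on $S^1$}, Geom. Topol. \textbf{24} (2020); arXiv:1808.02979.

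\bibitem{Mc} G. McShane, \emph{Simple geodesics and a series constant over Teichm\"uller space}, Invent. Math. \textbf{132} (1998).

\bibitem{Na} A. Navas, \emph{A remarkable family of left-ordered groups: central extensions of Hecke groups}, J. Algebra \textbf{328} (2011).

\bibitem{RW} C. Rourke and B. Wiest, \emph{Order automatic mapping class groups}, Pacific J. Math. \textbf{194} (2000).

\bibitem{SW} H. Short and B. Wiest, \emph{Orderings of mapping class groups after Thurston}, Enseign. Math. \textbf{46} (2000).

\bibitem{Su} H. L. Su, \emph{Formal language convexity in left-orderable groups}, Internat. J. Algebra Comput. \textbf{30} (2020).

\end{thebibliography}

\end{document}
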